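\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharpness of the NHIM theorem in the $C^\infty$ topology]{On the sharpness of the normally hyperbolic invariant manifold theorem in the $C^\infty$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Normal hyperbolicity forces an invariant manifold to persist, and the gap between the normal and tangential rates guarantees a certain regularity of its continuation. We study the sharpness of these conclusions when only $C^\infty$-small perturbations are allowed. If a smooth attracting invariant manifold is not normally hyperbolic, we show that arbitrarily $C^\infty$-small perturbations turn it into an attractor which is not a graph over it. For smooth attractors, this carries Ma\~n\'e's theorem from the $C^1$ to the $C^\infty$ topology. For an arbitrary normally hyperbolic manifold, we show that the continuation under a $C^\infty$-generic perturbation is no smoother than the gap predicts. This answers a question of Eldering. Nothing is assumed about the dynamics inside the manifold, and no closing lemma is used.
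\end{abstract}

\maketitle

\section{\sc Introduction}

Let $M$ be a closed Riemannian manifold and $f\in\Diff^\infty(M)$. Let $V\subset M$ be a closed connected $C^1$ submanifold with $0<\dim V<\dim M$ and $f(V)=V$. The derivative of $f$ induces two linear cocycles over $f|_V$: a cocycle $B$ on $TV$, and a cocycle $A$ on the normal bundle $N:=T_VM/TV$. We write $A^n_x$ and $B^n_x$ for their iterates at $x$.

\begin{Definition}
The cocycle $A$ is \emph{hyperbolic} if there is a continuous invariant splitting $N=N^s\oplus N^u$ such that $A|_{N^s}$ and $A^{-1}|_{N^u}$ are uniformly exponentially contracting. For real $r\geq1$, the manifold $V$ is \emph{$r$-normally hyperbolic} if, in addition, there are $C>0$ and $\lambda<1$ such that
\begin{equation}\label{rNH}
\|A^n|_{N^s_x}\|\,\|(B^n_x)^{-1}\|^r\leq C\lambda^n,\qquad
\|A^{-n}|_{N^u_x}\|\,\|(B^{-n}_x)^{-1}\|^r\leq C\lambda^n
\end{equation}
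for all $x\in V$ and $n\geq0$. \emph{Normally hyperbolic} means $1$-normally hyperbolic.
\end{Definition}

In the normally hyperbolic case, $N^s$ and $N^u$ lift to invariant subbundles $E^s$ and $E^u$ of $T_VM$, so this is the eventual relative notion of \cite{HPS}. Given a compact neighborhood $U$ of $V$, put
\[
V_g:=\bigcap_{n\in\Z}g^n(U).
\]
Suppose that $V$ is normally hyperbolic. By the normally hyperbolic invariant manifold (NHIM) theorem \cite{Fe,HPS,BB}, one can choose $U$ so that $V_f=V$ and, for $g$ close to $f$ in the $C^1$ topology, $V_g$ is a normally hyperbolic $C^1$ submanifold depending continuously on $g$ in the $C^1$ topology. If $g$ is smooth, then $V_g$ is of class $C^k$ for every integer $k<\sigma(g)$, where
\[
\sigma(g):=\sup\{r\geq1: V_g\text{ is $r$-normally hyperbolic}\}.
\]

Ma\~n\'e \cite{Ma} proved that this kind of persistence characterizes normal hyperbolicity. The perturbations in his proof are small only in the $C^1$ topology. For smooth perturbations, the obstructions to persistence or to additional regularity that we know of require special dynamics on $V$. They are found at periodic orbits, as in \cite[Section 1.2.1]{El}, or in skew products over hyperbolic systems \cite{KMY,HNW}. Related results for Anosov foliations are in \cite{Ha,HW}. For dissipative twist maps, Huang, Li and Wang \cite{HLW} determined the exact perturbation size beyond which the invariant graph can have corners, and \cite{KMW} gives thresholds for higher regularity.

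In general, the rate conditions may fail on $V$ without failing at any periodic orbit, and creating a suitable periodic orbit by a $C^\infty$-small perturbation is a closing problem. This leads to the following questions.

\begin{itemize}
\item \textbf{Question 1:} {\it Is normal hyperbolicity still necessary for persistence if only $C^\infty$-small perturbations are allowed?}
\item \textbf{Question 2:} {\it Does the loss of smoothness permitted by $\sigma(g)$ actually occur for a $C^\infty$-generic $g$?}
\end{itemize}

The genericity of the loss of smoothness was raised as an open question by Eldering \cite[Section 1.1.1]{El}.

\subsection{Main results}
We call $V$ an \emph{attractor} if $U$ can be chosen with $f(U)\subset\operatorname{int}U$ and $V_f=V$. When $V$ is smooth, we use the normal exponential map to identify a tubular neighborhood of $V$ with a neighborhood of the zero section of $N$. A \emph{graph over $V$} is a subset of this neighborhood which meets each fiber exactly once.

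\begin{Theorem}\label{T1}
Let $V$ be a $C^\infty$ submanifold which is an attractor of $f\in\Diff^\infty(M)$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] $V$ is normally hyperbolic.
\item[(ii)] For $g$ near $f$ in $\Diff^\infty(M)$, the set $V_g$ is a $C^1$ submanifold, and $V_g\to V$ in the $C^1$ topology as $g\to f$ in the $C^\infty$ topology.
\item[(iii)] For every $g$ in some neighborhood of $f$ in $\Diff^\infty(M)$, the set $V_g$ is a graph over $V$.
\end{enumerate}
\end{Theorem}

Statement (iii) asks for no regularity of the graph. Thus a smooth attractor which is not normally hyperbolic can be folded by an arbitrarily small smooth perturbation.

Our second result concerns all normally hyperbolic manifolds, including those of saddle type. For non-integer $r$, the symbol $C^r$ denotes the H\"older class.

\begin{Theorem}\label{T2}
Let $V$ be normally hyperbolic for $f\in\Diff^\infty(M)$. There are a neighborhood $\mathcal U$ of $f$ in $\Diff^\infty(M)$ and a residual set $\mathcal R\subset\mathcal U$ with the following property. For $g\in\mathcal R$, the manifold $V_g$ is not of class $C^r$ for any real $r>\sigma(g)$.
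\end{Theorem}

\begin{Remark}
Theorem~\ref{T2} answers Question 2 in general, although it makes no claim at the endpoint $r=\sigma(g)$. Theorem~\ref{T1} answers Question 1 for smooth attractors and, by inversion, for smooth repellers. We do not settle Question 1 for manifolds of saddle type, or when $V$ itself is only $C^1$.
\end{Remark}

\begin{Remark}\label{R}
If $N^u=0$ and $g\in\mathcal R$, then $V_g$ is $C^\infty$ if and only if no ergodic measure on $V_g$ has a negative tangential Lyapunov exponent. One cannot take $\mathcal R=\mathcal U$ in general, even if $V$ has no periodic points. Both assertions are checked in Section~\ref{S4}.
\end{Remark}

\subsection{A key ingredient: prescribing the invariant manifold}
Our argument has a parallel in the sharpness construction of \cite{HLW}. There the Herman--Mather formula expresses the perturbation through the dynamics on the invariant graph, so the graph can be chosen first. It is given corners along a periodic orbit, with the two sides of each corner following two different eigendirections, and the resulting perturbation is smooth.

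In our setting, for $g=h\circ f$, an analogue of the Herman--Mather formula is the invariance identity
\begin{equation}\tag{A}\label{A}
h^{-1}(V_g)=f(V_g).
\end{equation}
Suppose that $h$ is a small bump near a non-periodic point. The next lemma shows that, near this point, the right-hand side of \eqref{A} is $V$ up to a negligible error. Hence we can prescribe the shape of $V_g$ there. Its proof is the usual rescaling argument for hyperbolic cocycles.

\begin{Lemma}\label{response}
Suppose that $A$ is hyperbolic and that $q\in V$ is not periodic. Fix a smooth chart around $q$. Let $h_j$ be diffeomorphisms supported in this chart, of the form
\[
h_j(Z)=Z+\eps_j\beta_j(Z)v_j .
\]
Assume that $0<\eps_j\to0$, that $0\leq\beta_j\leq1$, that the supports of the $\beta_j$ shrink to $q$, and that the $v_j$ are unit vectors which, at $q$, project into $N^s_q$. Let $\Lambda_j$ be compact sets, invariant under $g_j=h_j\circ f$, with $\max_{\Lambda_j}d(\cdot,V)\to0$. Then
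\begin{enumerate}
\item[(a)] $\max_{\Lambda_j}d(\cdot,V)=O(\eps_j)$;
\item[(b)] $d(h_j^{-1}(p_j),V)=o(\eps_j)$ whenever $p_j\in\Lambda_j$ and $p_j\to q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Using a $C^1$ tubular neighborhood, regard a point $p$ near $V$ as a vector $Y(p)\in N$ of length comparable to $d(p,V)$. Put $\delta_j:=\max\{\eps_j,\max_{\Lambda_j}|Y|\}$ and take $p_j\in\Lambda_j$. Along a subsequence, $p_j\to p\in V$ and, for every $n\in\Z$,
\[
\delta_j^{-1}Y(g_j^np_j)\to w_n\in N_{f^np},\qquad |w_n|\leq1.
\]
Since $f$ is $C^1$ and preserves $V$, we have $\delta_j^{-1}Y(fg_j^{n-1}p_j)\to Aw_{n-1}$. Consequently, $w_n-Aw_{n-1}$ vanishes unless $f^np=q$. In that case it lies in $N^s_q$ and has length at most $C\limsup\eps_j/\delta_j$.

If (a) fails, pass to a subsequence with $\eps_j/\delta_j\to0$ and let $p_j$ maximize $|Y|$. Then $(w_n)$ is a nonzero bounded orbit of $A$, which contradicts hyperbolicity.

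For (b), we have $p=q$. As $q$ is not periodic, $w_n=Aw_{n-1}$ for all $n\neq0$. Boundedness gives $w_0\in N^s_q$ and $Aw_{-1}\in N^u_q$. Their difference lies in $N^s_q$, so $Aw_{-1}=0$. This vector is the limit of $\delta_j^{-1}Y(h_j^{-1}p_j)$, and $\delta_j=O(\eps_j)$ by (a).
\end{proof}

We then let the dynamics turn the prescribed shape from one Lyapunov direction toward another. In place of a periodic orbit we use a piece of length $L$ of a Lyapunov regular orbit. The main new point is that the bump can be placed in a small ball to which this piece does not return. Along the piece, $g$ then coincides with $f$. The cost of localizing the bump in the smooth topology is outweighed by the exponential gain along the orbit.

\medskip
\noindent\textbf{Notation convention.} For an ergodic measure $\mu$ on $V$, let $\chi(\mu)$ be the smallest Lyapunov exponent of $B$ and let $\nu(\mu)$ be the largest exponent of $A|_{N^s}$. We use the semi-uniform ergodic theorem \cite{Sc,SS}: if a subadditive sequence of continuous functions $a_n$ has negative mean growth rate for every ergodic measure, then $a_n\leq C-cn$ for some $C,c>0$. In particular,
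\begin{equation}\label{erg}
\text{the first inequality in \eqref{rNH} holds}\iff \nu(\mu)<r\chi(\mu)\ \text{ for every ergodic }\mu.
\end{equation}
The symbols $O$ and $o$ refer to $L\to\infty$ and are uniform in all time indices and points under consideration. We often omit the dependence on $L$.

\section{\sc Proof of Theorem \ref{T1}}

The NHIM theorem gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is immediate. Assume that (iii) holds on an open neighborhood $\mathcal U$ of $f$, on which we may also assume $g(U)\subset\operatorname{int}U$. Suppose that $V$ is not normally hyperbolic. We derive a contradiction.

\subsection{Reduction to a strict inequality}
Let $S_t$ be a smooth flow which, near $V$, multiplies the normal fibers by $e^t$. Choose $t_0>0$ so that $f_t:=S_t\circ f\in\mathcal U$ for $0\leq t\leq t_0$. The map $f_t$ agrees with $f$ on $V$, and its normal cocycle is $e^tA$. The set $V_{f_t}$ is a graph containing $V$, so it equals $V$.

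The backward orbit of a point on a Pesin unstable manifold of $f_t|_V$, taken in $M$, converges to $V$. Such a point therefore belongs to $\bigcap_{n\geq0}f_t^n(U)=V$. These manifolds are tangent to the sum of the Oseledets spaces of $T_VM$ with positive exponents \cite{Ru}. Hence $e^{t_0}A$ has no positive exponent for any ergodic measure. By the semi-uniform ergodic theorem, $e^tA$ is uniformly contracting for $0\leq t<t_0$. In particular, $N^s=N$.

By \eqref{erg}, some ergodic measure $\mu$ satisfies $\nu(\mu)\geq\chi(\mu)$. We replace $f$ by $f_{t_0/2}$. From now on, $A$ is uniformly contracting and the exponents of $\mu$ satisfy
\[
\chi<\nu<0,\qquad \gamma:=\nu-\chi>0.
\]

\subsection{A regular orbit and a tilted fiber}
If $\mu$ has no atoms, let $x$ be a $\mu$-typical point. Otherwise $\mu$ is carried by a periodic orbit. Since $\chi<0$, we can then take a non-periodic $x\in V$ whose orbit converges exponentially to that periodic orbit.

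In both cases $x$ is not periodic, and $A$ and $B$ are forward Lyapunov regular along $x_n:=f^nx$, with the exponents of $\mu$. In the second case this follows from the perturbation theorem in \cite[Section 4]{Ru}. Regularity gives the following standard estimates \cite{BP}. For $0\leq n\leq n+m\leq L$,
\begin{equation}\label{reg1}
\|A^m_{x_n}\|\leq e^{\nu m+o(L)},\qquad \|(B^m_{x_n})^{-1}\|\leq e^{-\chi m+o(L)},
\end{equation}
with equality when $(n,m)=(0,L)$. There are also $\chi'\in(\chi,\nu)$ and a $B$-invariant splitting $T_{x_n}V=E_n\oplus E'_n$, with projections $\Pi,\Pi'$ of norm at most $e^{o(L)}$, such that
\begin{equation}\label{reg2}
\|B^m|_{E_n}\|\leq e^{\chi m+o(L)},\qquad \|(B^m|_{E'_n})^{-1}\|\leq e^{-\chi' m+o(L)}.
\end{equation}
In particular, $\|B^n|_{E_0}\|\to0$ as $n\to\infty$.

Around each $z\in V$ we use coordinates $(\xi,y)\in T_zV\times N_z$, given by the exponential map of $V$ and radial parallel transport in $N$. These charts have uniformly bounded derivatives and are isometric at the origin. In them, $V=\{y=0\}$ and the fibers are the sets $\{\xi=\mathrm{const}\}$. From the chart at $x_n$ to the chart at $x_{n+1}$, the map $f$ reads
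\begin{equation}\label{taylor}
(\xi,y)\longmapsto\bigl(B_n\xi+R_ny+O(|\xi|^2+|y|^2),\ A_ny+O(|y|(|\xi|+|y|))\bigr),
\end{equation}
where $A_n=A_{x_n}$, $B_n=B_{x_n}$, and the $R_n$ are bounded.

Fix a cutoff $\beta_0$ equal to $1$ near the origin. For a linear map $\Theta:N_z\to T_zV$, consider the shear $T_\Theta(\xi,y):=(\xi-\beta_0(\xi,y)\Theta y,\,y)$. The set $\mathcal U$ contains all smooth maps in some $C^\kappa$-neighborhood of $f$, with $1\leq\kappa<\infty$. Hence there is $\delta>0$ such that $T_\Theta gT_\Theta^{-1}\in\mathcal U$ whenever $\|\Theta\|\leq\delta$ and the smooth map $g$ is sufficiently $C^\kappa$-close to $f$. The invariant set $T_\Theta(V_g)$ is then contained in a graph. We conclude:
\begin{equation}\label{nofold}
\text{for such $g$ and $\Theta$, the set $V_g$ has at most one point on $\{\xi=\Theta y\}$ near the origin.}
\end{equation}

Given $\Theta:N_{x_L}\to T_{x_L}V$ with $\|\Theta\|\leq\delta$, we study the linear problem
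\begin{equation}\label{bvp}
\xi_{n+1}=B_n\xi_n+R_ny_n+\tau_n,\qquad y_{n+1}=A_ny_n+\tau'_n\quad(0\leq n<L),\qquad \xi_L=\Theta y_L.
\end{equation}
For prescribed $y_0$ and forcing terms $\tau_n,\tau_n'$, its unique solution is
\begin{equation}\label{sol}
\begin{aligned}
y_n&=A^n_xy_0+\sum_{m<n}A^{n-m-1}_{x_{m+1}}\tau'_m,\\
\xi_n&=(B^{L-n}_{x_n})^{-1}\Theta y_L-\sum_{m=n}^{L-1}(B^{m+1-n}_{x_n})^{-1}(R_my_m+\tau_m).
\end{aligned}
\end{equation}
Let $\Gamma_\Theta$ be the linear map $y_0\mapsto\xi_0$ obtained for zero forcing.

\begin{Lemma}\label{tilt}
One can choose $\Theta$ with $\|\Theta\|=\delta$ so that $\Gamma:=\Gamma_\Theta$ has norm $e^{\gamma L+o(L)}$.
\end{Lemma}

\begin{proof}
The upper bound follows from \eqref{reg1} and \eqref{sol}. For the lower bound, note that
\[
\Gamma_\Theta-\Gamma_{-\Theta}=2(B^L_x)^{-1}\Theta A^L_x .
\]
For a suitable $\Theta$ of rank one and norm $\delta$, the right-hand side has norm $2\delta\|(B_x^L)^{-1}\|\|A_x^L\|=e^{\gamma L+o(L)}$. One of $\pm\Theta$ is therefore as required.
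\end{proof}

\subsection{Construction of the perturbation}
Put $c:=\gamma/(4\kappa)$.

\begin{Lemma}\label{annulus}
For large $L$ there is $\rho\in[e^{-2cL},e^{-cL}]$ such that $d(x_n,x)\notin[\rho/2,2\rho]$ for $1\leq n\leq L$.
\end{Lemma}

\begin{proof}
Since $x$ is not periodic, the minimal time between two visits of an orbit to the ball of radius $2e^{-cL}$ around $x$ tends to infinity. Hence only $o(L)$ of the points $x_1,\dots,x_L$ lie in this ball. On the other hand, the number of admissible $\rho$ with pairwise disjoint intervals $[\rho/2,2\rho]$ grows linearly in $L$.
\end{proof}

Set $\eps:=\rho/\|\Gamma\|=\rho e^{-\gamma L+o(L)}$. Choose unit vectors $v\in N_x$ and $\omega\in T_xV$ with $\Gamma(\eps v)=\rho\omega$. Fix a smooth function $0\leq\beta\leq1$ on $T_xV\times N_x$, equal to $1$ on the ball of radius $1/16$ and supported in the ball of radius $1/8$. In the chart at $x$, define
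\[
h(\xi,y):=\Bigl(\xi,\ y+\eps\,\beta\Bigl(\frac{\xi-\rho\omega}{\rho},\frac y\rho\Bigr)v\Bigr),\qquad g:=h\circ f .
\]
The $C^\kappa$-distance from $h$ to the identity is $O(\eps\rho^{-\kappa})\leq e^{-\gamma L/2+o(L)}$. Thus, for large $L$, the map $g$ belongs to $\mathcal U$ and satisfies \eqref{nofold}.

The compact set $V_g$ is the graph of a continuous section, which we write as $y=\Psi(\xi)$ in the chart at $x$. Since $V_f=V$ and $g\to f$, we have $\max_{V_g}d(\cdot,V)\to0$. Lemma~\ref{response} and $\eps=o(\rho)$ now give
\begin{equation}\label{shape}
\Psi(\xi)=j\eps v+o(\eps)\qquad\text{for }|\xi-j\rho\omega|\leq\rho/19,\quad j=0,1.
\end{equation}

\begin{Lemma}\label{est}
Suppose that $|y_0|\leq2\eps$ and
\begin{equation}\label{forcing}
|\tau_n|\leq\rho e^{\chi n-cL/2},\qquad |\tau'_n|\leq\eps e^{\nu n-cL/2}\qquad(0\leq n<L).
\end{equation}
Then the solution of \eqref{bvp} has the following properties.
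\begin{enumerate}
\item[(a)] $|y_n|\leq\eps e^{\nu n+o(L)}$ and $|\xi_n|+|y_n|\leq\rho e^{\chi n+o(L)}$.
\item[(b)] $\xi_0=\Gamma y_0+o(\rho)$.
\item[(c)] There is $n_0$, independent of $L$, such that $|\xi_n|+|y_n|\leq\rho/8$ for $n_0\leq n\leq L$ and large $L$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $m\leq L$ we have $\eps e^{\nu m}\leq\rho e^{\chi m+o(L)}$. Inserting this and \eqref{reg1} into \eqref{sol} gives (a). The terms of \eqref{sol} which come from the forcing carry the additional factor $e^{-cL/2}$. This gives (b).

For (c), apply $\Pi'$ to the formula for $\xi_n$ and use \eqref{reg2}. Since $\chi<\chi'<\nu<0$,
\[
|\Pi'\xi_n|\leq e^{o(L)}\sum_{m=n}^{L}e^{-\chi'(m-n)}\bigl(\eps e^{\nu m}+\rho e^{\chi m-cL/2}\bigr)
\leq\rho e^{o(L)}\bigl(e^{-(\chi'-\chi)L}+e^{-cL/2}\bigr)=o(\rho).
\]
Together with (b), this gives $|\Pi\xi_0|\leq3\rho$. Solving the $\Pi$-component of \eqref{bvp} forward in time, we obtain
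\[
|\Pi\xi_n|\leq3\rho\,\|B^n|_{E_0}\|+(\eps+\rho e^{-cL/2})e^{o(L)}=3\rho\,\|B^n|_{E_0}\|+o(\rho).
\]
Finally, $|y_n|=o(\rho)$ and $\|B^n|_{E_0}\|\to0$.
\end{proof}

\subsection{Two orbits ending on one fiber}
For $j=0,1$, let $\mathcal K_j$ be the set of all $(y_0,\tau,\tau')$ satisfying \eqref{forcing} and $|y_0-j\eps v|\leq\eps/20$. It is compact, convex and finite-dimensional. Define a continuous map on $\mathcal K_j$ as follows. Solve \eqref{bvp}, replace $y_0$ by $\Psi(\xi_0)$, and replace $(\tau_n,\tau'_n)$ by the nonlinear remainders in \eqref{taylor}, evaluated at $(\xi_n,y_n)$.

By Lemma~\ref{est}(b), we have $|\xi_0-j\rho\omega|\leq\rho/19$. By \eqref{shape}, the new value of $y_0$ is therefore $j\eps v+o(\eps)$. By Lemma~\ref{est}(a) and $\rho\leq e^{-cL}$, the new forcing terms are bounded by
\[
\rho e^{\chi n-cL+o(L)}\qquad\text{and}\qquad \eps e^{\nu n-cL+o(L)}.
\]
For large $L$, the map thus sends $\mathcal K_j$ into itself, and it has a fixed point by Brouwer's theorem. This fixed point describes an $f$-orbit segment $p^j_0,\dots,p^j_L$ with $p^j_0\in V_g$ and $p_L^j\in\{\xi=\Theta y\}$. Moreover, $p^0_0\neq p_0^1$.

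We claim that $p^j_n\notin\operatorname{supp}h$ for $1\leq n\leq L$. The points of $\operatorname{supp}h$ are at distance between $3\rho/4$ and $5\rho/4$ from $x$. For $n\geq n_0$, the claim follows from Lemmas~\ref{annulus} and~\ref{est}(c). For $1\leq n<n_0$, it holds because $p^j_n\to x_n\neq x$.

Both segments are therefore $g$-orbits. Their endpoints $p^0_L$ and $p_L^1$ are distinct points of $V_g\cap\{\xi=\Theta y\}$, and they tend to the origin of the chart at $x_L$. This contradicts \eqref{nofold} and proves Theorem~\ref{T1}.\qed

\section{\sc Proof of Theorem \ref{T2}}

Choose a smooth submanifold $V_*$ which is $C^1$-close to $V$. For $g$ in an open neighborhood $\mathcal U$ of $f$, the manifold $V_g$ is the graph of a section $\Psi_g$ of the normal bundle of $V_*$, and $g\mapsto\Psi_g$ is continuous into $C^1$. The theorem is a consequence of the following statement, which applies at every point of $\mathcal U$.

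\begin{Proposition}\label{P}
Let $r>1$. If $\|\Psi_g\|_{C^r}$ is bounded for $g$ in a neighborhood of $f$ in $\Diff^\infty(M)$, then $\sigma(f)\geq r$.
\end{Proposition}

We compare two evaluations of a finite difference of $V_g$ along a fast stable manifold. Lemma~\ref{response} shows that it is as large as the bump, while the $C^r$ bound at a later time shows that it is exponentially small. Obstructions along fast stable manifolds also underlie \cite{Ha,HW,BC}.

\subsection{Normal form coordinates}
Suppose that $\sigma(f)<r$ and choose $r'\in(\sigma(f),r)$. After replacing $f$ by $f^{-1}$ if necessary, \eqref{erg} gives an ergodic measure $\mu$ with $\nu\geq r'\chi$. Normal hyperbolicity gives $\nu<\min\{0,\chi\}$. Hence
\begin{equation}\label{gap}
r\chi<\nu<\chi<0.
\end{equation}
Let $k$ be the largest integer strictly smaller than $r$, and let $E_\ell$ denote the Oseledets space of $T_VM$ with exponent $\ell$. Write
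\[
TV=E_\chi\oplus E^c,\qquad E^s=E_\nu\oplus E^{ss},
\]
where $E^c$ and $E^{ss}$ are the sums of the remaining Oseledets spaces. Then $F:=E_\chi\oplus E^s$ is the sum of all $E_\ell$ with $\ell\leq\chi$.

We use the normal form theorem of Kalinin and Sadovskaya \cite{KS}; see also \cite{Me}. For $\mu$-almost every $x$, the Pesin stable manifold tangent to $F_x$ has a $C^\infty$ parametrization $\Phi_x:F_x\to M$, measurable in $x$, with $\Phi_x(0)=x$ and $D\Phi_x(0)=\mathrm{Id}$, such that
\[
f^n\circ\Phi_x=\Phi_{f^nx}\circ P^n_x .
\]
Here $P_x^n$ is a polynomial map whose $E_\ell$-component contains only monomials in variables of exponents $\ell_1,\dots,\ell_m$ with $\ell\leq\ell_1+\dots+\ell_m$. By the stable manifold theorem,
\begin{equation}\label{lip}
\text{the Lipschitz constant of $f^n\circ\Phi_x$ on a small fixed ball tends to $0$ as $n\to\infty$.}
\end{equation}
Write the points of $F$ as $(a,y,b)\in E_\chi\oplus E_\nu\oplus E^{ss}$. By \eqref{gap}, we have $\nu/\chi<r$, and so
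\begin{equation}\label{nf}
P^n_x(a,y,b)=\bigl(Df^na,\ Df^ny+Q_n(a),\ *\,\bigr),\qquad \deg Q_n\leq k.
\end{equation}

Extend $\Phi_x$ to a chart of $M$ around $x$ by
\[
(a,c;y,b,w)\longmapsto\exp_x\bigl(\exp_x^{-1}\Phi_x(a,y,b)+c+w\bigr),\qquad c\in E^c_x,\quad w\in E^u_x .
\]
In this chart we use the norm which makes the five subspaces orthogonal. There is a set $X$ of positive measure on which the charts have a uniform size and are, together with their inverses, uniformly bounded in $C^{k+2}$. For $g$ close to $f$, the manifold $V_g$ is then, in each chart centered in $X$, the graph of a function $(a,c)\mapsto(y,b,w)$. This function is defined on a ball of uniform size and has uniformly bounded $C^r$-norm. Fix a typical $x\in X$, and let $L\to\infty$ through its return times to $X$.

We also use the unstable cone field of $V$ in an adapted metric \cite{HPS,Go}. Call two nearby points $p,p'$ close to $V$ an \emph{unstable pair} if $\exp_p^{-1}p'$ lies in the unstable cone. There are $\lambda<1$ and $C>0$ with the following properties.
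\begin{enumerate}
\item[(U1)] The map $f$ sends an unstable pair to an unstable pair, as long as the points stay close to $V$ and to each other. It multiplies their distance by at least $1/\lambda$.
\item[(U2)] An unstable pair satisfies $d(p,p')\leq C\bigl(d(p,V)+d(p',V)\bigr)$.
\end{enumerate}
For $p$ near $x$, let $\hat p$ be obtained by setting the coordinate $w$ of $p$ equal to zero. Then $(\hat p,p)$ is an unstable pair. If $E^u=0$, then $\hat p=p$ and the uses of (U1) and (U2) below are unnecessary.

\subsection{Proof of Proposition \ref{P}}

\noindent\textit{Step 1. A stable curve in $V$.}
For small $a\in E_\chi(x)$, let $q(a)$ be the point of $V$ over $(a,0)$. The point $\hat q(a)$ lies on the stable manifold $\Phi_x(F_x)$, so its forward orbit stays within $O(|a|)$ of $V$. By (U1) and (U2), the iterates of $\hat q(a)$ and $q(a)$ remain an unstable pair at distance $O(|a|)$ forever. By (U1), the two points coincide. Hence $q(a)\in\Phi_x(F_x)$.

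A stable manifold contains at most one periodic point, so we can fix a small $a_*$ for which $q_*:=q(a_*)$ is not periodic. Fix unit vectors $\omega\in E_\chi(x)$ and $v\in E_\nu(x)$. At $q_*$, the coordinate vector $v$ is tangent to $\Phi_x(F_x)$, so its forward iterates tend to zero. It therefore projects into $N^s_{q_*}$.

\medskip
\noindent\textit{Step 2. A point without early returns.}
We claim that there is $a_0=a_0(L)\to a_*$ such that $q_0:=q(a_0)$ satisfies
\begin{equation}\label{hole}
d(f^nq_0,q_0)\geq L^{-3}\qquad(1\leq n\leq L^2).
\end{equation}
The curve $t\mapsto q(a_*+t\omega)$ is bi-Lipschitz. By \eqref{lip}, there is $n_1$ such that, for each $n\geq n_1$, the values of $t$ violating the inequality in \eqref{hole} form a set of diameter $O(L^{-3})$. The union of these sets over $n_1\leq n\leq L^2$ has measure $O(L^{-1})$. Some $t=O(L^{-1})$ thus avoids all of them. For $1\leq n<n_1$, the inequality holds because $q_*$ is not periodic. This proves the claim.

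\medskip
\noindent\textit{Step 3. The perturbation.}
Put $\rho:=L^{-4}$ and $\eps:=e^{-\sqrt L}$. Fix a smooth function $0\leq\beta\leq1$ with $\beta(0)=1$, supported in the ball of radius $1/2$. In the chart at $x$, define
\[
h(Z):=Z+\eps\,\beta\Bigl(\frac{Z-q_0}{\rho}\Bigr)v,\qquad g:=h\circ f .
\]
Since $\eps\rho^{-m}\to0$ for every $m$, we have $g\to f$ in the $C^\infty$ topology.

For $0\leq j\leq k+1$, put $a_j:=a_0+j\rho\omega$. Let $q_j\in V$ and $p_j\in V_g$ be the points over $(a_j,0)$. The point $h^{-1}(p_j)$ also lies over $(a_j,0)$. By Lemma~\ref{response}(b), it equals $q_j+o(\eps)$. Applying $h$, we get
\begin{equation}\label{values}
p_0=q_0+\eps v+o(\eps),\qquad p_j=q_j+o(\eps)\quad(1\leq j\leq k+1).
\end{equation}
For a finite sequence $z=(z_j)$, write $\Delta z:=\sum_{j=0}^{k+1}(-1)^j\binom{k+1}{j}z_j$. Taking $y$-coordinates in \eqref{values} gives
\begin{equation}\label{lower}
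\Delta y(p)-\Delta y(q)=\eps v+o(\eps).
\end{equation}

\medskip
\noindent\textit{Step 4. The orbits of the $p_j$ avoid the bump.}
The points $\hat p_j$, $q_j$ and $q_0$ lie on $\Phi_x(F_x)$. By \eqref{lip} and \eqref{values}, for all $n\geq0$,
\begin{equation}\label{close}
d(f^n\hat p_j,f^nq_j)=O(\eps),\qquad d(f^nq_j,f^nq_0)=O(\rho).
\end{equation}
We show by induction on $n\leq L^2$ that $g^np_j=f^np_j$ and that $(f^n\hat p_j,f^np_j)$ is an unstable pair.

Assume that this holds for some $n<L^2$. Both points of the pair are within $O(\eps)$ of $V$, by \eqref{close} and Lemma~\ref{response}(a). By (U2), their distance is $O(\eps)$, with a constant independent of $n$. Hence their images form an unstable pair, and $f^{n+1}p_j$ is within $O(\rho)$ of $f^{n+1}q_0$. By \eqref{hole}, the point $f^{n+1}p_j$ is outside $\operatorname{supp}h$. This completes the induction.

At time $L^2$, the distance within the pair is still $O(\eps)$. Going back to time $L$ by (U1), we obtain
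\begin{equation}\label{super}
d(f^L\hat p_j,V_g)=O(\lambda^{L^2-L}).
\end{equation}

\medskip
\noindent\textit{Step 5. The $C^r$ bound at time $L$.}
By \eqref{lip}, the points $f^L\hat p_j$ lie in the local stable manifold of $f^Lx\in X$, and their distance to $f^Lx$ tends to zero. By \eqref{nf}, their coordinates in the chart at $f^Lx$ satisfy $c=w=0$ and
\[
a=Df^La_j,\qquad y=y_j^L:=Df^Ly(p_j)+Q_L(a_j).
\]
The points $Df^La_j$ form an arithmetic progression with step at most $e^{\chi L+o(L)}$. In this chart, $V_g$ is the graph of a function with bounded $C^r$-norm. Since $k<r\leq k+1$, the $(k+1)$-th difference of this function along the progression is at most $e^{r\chi L+o(L)}$. With \eqref{super}, this gives
\[
|\Delta y^L|\leq e^{r\chi L+o(L)}.
\]
The term $Q_L(a_j)$ is a polynomial of degree at most $k$ in $j$, so $\Delta$ annihilates it. Therefore $\Delta y^L=Df^L\Delta y(p)$. As $\Delta y(p)\in E_\nu(x)$, we conclude that
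\[
|\Delta y(p)|\leq e^{(r\chi-\nu)L+o(L)}.
\]
The same argument applies to the points $q_j\in V\cap\Phi_x(F_x)$ and gives the same bound for $|\Delta y(q)|$. Since $r\chi<\nu$ and $\eps=e^{-\sqrt L}$, these two bounds contradict \eqref{lower}. This proves Proposition~\ref{P}.\qed

\subsection{The residual set}
For a rational non-integer $r>1$ and a positive integer $K$, put
\[
\mathcal F_{r,K}:=\{g\in\mathcal U:\|\Psi_g\|_{C^r}\leq K\}.
\]
This set is closed in $\mathcal U$, by the continuity of $g\mapsto\Psi_g$ and the Arzel\`a--Ascoli theorem. Its boundary is thus closed and nowhere dense. Let $\mathcal R$ be the complement of the union of these countably many boundaries.

Suppose that $g\in\mathcal R$ and that $V_g$ is of class $C^r$ for some $r>1$. For each rational non-integer $r'\in(1,r)$, the map $g$ belongs to some $\mathcal F_{r',K}$, and hence to its interior. Proposition~\ref{P}, applied at $g$, gives $\sigma(g)\geq r'$. Therefore $\sigma(g)\geq r$, which proves Theorem~\ref{T2}.\qed

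\section{\sc Verification of Remark \ref{R}}\label{S4}

If $N^u=0$, then \eqref{erg} gives
\[
\sigma(g)=\inf\bigl\{\nu(\mu)/\chi(\mu):\ \mu\text{ ergodic on }V_g,\ \chi(\mu)<0\bigr\},
\]
with $\inf\emptyset=\infty$. If no such measure exists, then $V_g$ is $C^\infty$ by the NHIM theorem. Otherwise $\sigma(g)<\infty$, and for $g\in\mathcal R$ Theorem~\ref{T2} shows that $V_g$ is not $C^\infty$.

For the second assertion, consider on $\T^2\times\T\times\T$ the map
\[
f(x,\theta,y):=(Hx,\ \theta+\alpha,\ \psi(y)).
\]
Here $H$ is a hyperbolic toral automorphism whose contracting eigenvalue has modulus $\lambda_-$, the number $\alpha$ is irrational, and $\psi$ is a smooth circle diffeomorphism with $\psi(0)=0$ and $\psi'(0)=\lambda\in(0,1)$. The smooth attractor $V=\{y=0\}$ has no periodic points. Every ergodic measure on it has $\chi=\log\lambda_-$ and $\nu=\log\lambda$.

If $\lambda<\lambda_-$, then $V$ is normally hyperbolic and $\sigma(f)=\log\lambda/\log\lambda_-$ is finite, although $V$ is smooth. Thus $f\notin\mathcal R$. If $\lambda\geq\lambda_-$, including the case of equality, Theorem~\ref{T1} gives arbitrarily $C^\infty$-small perturbations whose attractor is not a graph.

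\end{document}
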